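\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Noise}{\mathrm{N}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bpi}{\boldsymbol{\pi}}

\title{Learning Monotone Decision Trees in Subpolynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

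\begin{document}
\maketitle

\begin{abstract}
We study the problem of learning a monotone function $f:\zo^n\to\zo$ that has a decision tree of size $s$, given only uniformly random examples. For constant error $\eps$, O'Donnell and Servedio gave an algorithm that runs in time $\poly(n,s)$. For $\eps=1/s$, the fastest known algorithms take quasipolynomial time.

Our main result is an algorithm that runs in time $\wt O(n)\cdot 2^{\wt O(\sqrt{\log s}/\eps)}$, which is \emph{subpolynomial} in $s$ for constant $\eps$. With other parameters, the same algorithm runs in time $\wt O(n)\cdot (s/\eps)^{O(\log\log(s/\eps))}$ for every $\eps$. For all $\eps$ between $1/s$ and a small constant, the better of these bounds is optimal up to a factor $O((\log\log s)^2)$ in the exponent, even among algorithms that make queries. The algorithm follows one branch of an influence-greedy tree far below the depth at which the examples run out, and recovers the influences it needs there from low-degree Fourier coefficients.

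We also show that every input of a monotone function with a depth-$d$ tree can be certified from random examples in time $\wt O(n)\cdot d^{O(d)}$, and we give faster learners for monotone functions with small certificates.
\end{abstract}

\section{Introduction}

How much can one find out about a monotone function $f:\zo^n\to\zo$ without ever choosing where to evaluate it? Monotonicity helps in one basic way. The influence of a variable is proportional to its correlation with $f$, so it can be estimated from random examples. Functions with small decision trees are a standard test of how far this goes. We measure a tree by its \emph{size}, the number of its leaves, or by the following finer quantity.

\begin{definition}[Expected depth]
For a decision tree $T$, let $\Delta(T)$ be the expected number of variables that $T$ reads on a uniformly random input. Let $\Delta(f)$ be the minimum of $\Delta(T)$ over trees that compute $f$.
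\end{definition}

A function with a tree of size $s$ has $\Delta(f)\le\log s$. Our subject is the following task.

\begin{quote}
\textbf{Learning Problem:} \textsl{Given uniformly random examples $(\bx,f(\bx))$ of a monotone function $f$ that has a decision tree of size $s$, output a hypothesis $h$ with $\Pr[h(\bx)\ne f(\bx)]\le\eps$.}
\end{quote}

The hypothesis may have any form. All our time bounds cover both producing $h$ and evaluating it on an input.

\paragraph{Motivation.}
Without monotonicity, this problem contains the problem of learning $(\log s)$-juntas, and it needs $n^{\Omega(\log s)}$ statistical queries~\cite{BFJKMR94}. Monotone decision trees are among the richest classes known to be learnable from random examples in polynomial time~\cite{OS07}, although only for constant error.

The problem is also closely tied to explaining predictions. Blanc, Koch, Lange, and Tan~\cite{BKLT22} find a certificate for a monotone function's value with very few \emph{queries}, by repeatedly restricting an influential variable. They ask whether their techniques lead to new learning algorithms for monotone functions. With random examples alone, their certification algorithm falls back on exhaustive search. The obstacle is that after $j$ restrictions, only a $2^{-j}$ fraction of the examples remains. We show how to keep restricting after no example remains.

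\subsection{Our results}

Throughout, $0<\eps\le 1/2$, $s\ge2$ and $\Delta\ge1$, and the algorithm is given these parameters.

\subsubsection{Subpolynomial time for moderate error}

\begin{theorem}[Learning in subpolynomial time]\label{thm:main}
Given uniformly random examples of a monotone $f:\zo^n\to\zo$ with $\Delta(f)\le\Delta$, our algorithm w.h.p.\ learns $f$ to error $\eps$ in time
\[
\wt O(n)\cdot \exp\Big(O\Big(\frac{\sqrt{\Delta}}{\eps}\,\log^2\frac{\Delta}{\eps}\Big)\Big).
\]
In particular, for constant $\eps$, monotone functions with size-$s$ decision trees are learnable in time $\wt O(n)\cdot 2^{O(\sqrt{\log s}\,(\log\log s)^2)}=\wt O(n)\cdot s^{o(1)}$.
\end{theorem}

The bound of~\cite{OS07} is $\poly(n)\cdot 2^{O(\Delta/\eps^2)}$, so Theorem~\ref{thm:main} takes the square root of the exponent, up to logarithmic factors. Bshouty and Tamon~\cite{BT96} showed that all monotone functions are learnable in time $2^{\wt O(\sqrt n/\eps)}$. Theorem~\ref{thm:main} says that $n$ in their bound can be replaced by the number of variables one needs to \emph{read}, although the learner is not told which variables these are and they change from input to input.

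\subsubsection{Almost polynomial time for every error}

\begin{theorem}[Learning to high accuracy]\label{thm:small}
Given $\poly(s/\eps)\cdot\log n$ uniformly random examples of a monotone $f:\zo^n\to\zo$ with a decision tree of size $s$, our algorithm w.h.p.\ learns $f$ to error $\eps$ in time
\[ \wt O(n)\cdot (s/\eps)^{O(\log\log (s/\eps))}. \]
\end{theorem}

For $\eps=1/\poly(s)$, the best earlier bound we know of is $\poly(n)\cdot s^{O(\log s)}$.

The two theorems are close to optimal. The next claim is proved by a standard construction, and Blais et al.~\cite{BCOST15} established it for $\eps\ge d^{-1/12}$.

\begin{claim}[Lower bound]\label{claim:lb}
There is a constant $\eps_0>0$ such that the following holds for all large $d\le n$ and all $\eps\le\eps_0$. Learning monotone functions of $x_1,\dots,x_d$ to error $\eps$ with probability $2/3$ requires $2^{\Omega(\min\{\sqrt d/\eps,\;d\})}$ examples or queries.
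\end{claim}

These functions have trees of size $2^d$. Hence for every $1/s\le\eps\le\eps_0$, the exponent in the complexity of the Learning Problem is
\[ \min\big\{\sqrt{\log s}/\eps,\ \log s\big\}, \]
up to a factor $O((\log\log s)^2)$.

\subsubsection{Certification and other settings}

A \emph{certificate} for $f$'s value on $x^\star$ is a set of coordinates such that $f$ is constant on the inputs that agree with $x^\star$ there. The certificate complexity $C(f)$ is the least $k$ such that every input has a certificate of size at most $k$.

\begin{theorem}[Certification from random examples]\label{thm:cert}
Let $f$ be a monotone function with a decision tree of depth $d\ge2$. W.h.p.\ over $O(4^d d\log n)$ uniformly random examples, the following holds for all inputs $x^\star$ at once. In time $\wt O(n)\cdot d^{O(d)}$, our algorithm outputs $f(x^\star)$ and a certificate for it of size at most $C(f)$.
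\end{theorem}

The exhaustive search of~\cite{BKLT22} tries $\binom nd$ sets, or $2^{O(d^2)}$ sets if irrelevant variables are discarded first. Section~\ref{sec:other} also treats monotone functions with small certificates, monotone DNFs whose CNFs are not too large, and monotone forests. Table~\ref{table} collects the main bounds.

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|l|c|c|c|}
\hline
Monotone target & Earlier time & This work & Lower bound\\ \hline\hline
Size-$s$ tree, constant $\eps$ & $s^{O(1)}$ & $2^{O(\sqrt{\log s}(\log\log s)^2)}$ & $2^{\Omega(\sqrt{\log s})}$\\ \hline
Size-$s$ tree, $\eps=1/s$ & $s^{O(\log s)}$ & $s^{O(\log\log s)}$ & $s^{\Omega(1)}$\\ \hline
$C(f)\le k$, constant $\eps$ & $2^{O(k^2)}$ & $2^{O(k\log^2k)}$ & $2^{\Omega(\sqrt k)}$\\ \hline
Size-$s$ DNF and CNF, constant $\eps$ & $s^{O(\log s)}$ & $s^{O((\log\log s)^2)}$ & $2^{\Omega(\sqrt{\log s})}$\\ \hline
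Depth-$d$ tree, certification & $2^{O(d^2)}$ & $d^{O(d)}$ & $\Omega(2^d)$~\cite{BKLT22}\\ \hline
\end{tabular}
\caption{Running times from uniformly random examples, omitting $\poly(n)$ factors.}
\label{table}
\end{table}

\subsection{Prior work on learning and certifying monotone functions}

\paragraph{\cite{OS07}.}
O'Donnell and Servedio proved that a monotone function has total influence at most $\sqrt{\Delta(f)}$. By Friedgut's theorem~\cite{Fri98}, it is then close to a polynomial of degree $O(\sqrt\Delta/\eps)$ in $2^{O(\sqrt\Delta/\eps)}$ variables. They find these variables and estimate all low-degree coefficients on them, which takes time $2^{O(\Delta/\eps^2)}$. We use their inequality. Our saving comes from working with only $\poly(\Delta/\eps)$ variables for each input.

\paragraph{\cite{BLT20} and its successors.}
Blanc, Lange, and Tan analyzed the tree that always splits on the most influential variable. They used the inequality of O'Donnell, Saks, Schramm, and Servedio (OSSS)~\cite{OSSS05}, with total influence as a potential, and our progress argument is an approximate version of theirs. Applying the two-function OSSS inequality to a smoothed target is an idea from~\cite{BGLT20a,BLT22}. Building only the branch followed by a given input appears in~\cite{BGLT20b,BLT21,BLT22}. All of these algorithms either choose which inputs get labeled or draw enough examples to reach the nodes they split. The new ingredient here is a way to avoid both.

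The proper learner of Blanc, Lange, Qiao, and Tan~\cite{BLQT22} needs only random examples for monotone targets and takes time $\poly(n)\cdot(s/\eps)^{O(\log((\log s)/\eps))}$. It outputs an explicit size-$s$ tree, which our algorithm does not.

\paragraph{Other related work.}
With queries, all decision trees are learnable in polynomial time~\cite{KM93}, functions of total influence $I$ are learnable to constant error in time $\poly(n)\cdot2^{O(I\log I)}$~\cite{KKLMS20}, and monotone functions can be certified with $O(C(f)\log n)$ queries~\cite{GM23}. From random examples, the best bound for $s$-term monotone DNFs is $\poly(n)\cdot(s\log(s/\eps))^{O(\log(s/\eps))}$~\cite{Ser04,Fel12}. Superpolynomial statistical query lower bounds are known for monotone formulas of depth three~\cite{FLS11} and, recently, for monotone DNFs~\cite{FG26}.

\section{Overview of our algorithm and its analysis}

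To predict $f(x^\star)$ using queries, one can find the most influential variable of $f$, fix it as in $x^\star$, and repeat. After $D=\poly(\Delta/\eps)$ steps the restricted function is usually almost constant. Running this procedure on the examples that agree with $x^\star$ would take about $2^D$ examples. We want to use $2^{\wt O(\sqrt\Delta)}$ of them, so most nodes on the branch will be reached by no example at all.

\subsection{The three components of our algorithm}

\begin{enumerate}
\item \textsl{Extrapolating to a deep node.} Suppose that $g$ is monotone and that the variables in $L$ have been fixed as in $x^\star$. Then the influence of $i$ on the restricted function is
\[ \sum_{A\subseteq L}\wh g(A\cup\{i\})\,\chi_A(x^\star). \]
Each coefficient can be estimated from the \emph{whole} sample. If $g$ has degree $t$, the sum has only $D^{O(t)}$ terms. If $g$ only has a small Fourier tail above degree $t$, we drop the tail. The tail is one fixed function, so its average effect is small however adaptively $L$ was chosen.

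\item \textsl{Smoothing.} The influences we must detect can be as small as $1/\poly(\Delta)$, so the tail must be smaller still. For $g=f$ this can force $t=\Omega(\Delta)$, as majority shows. We instead let $g$ be $f$ under noise of rate about $\eps/\sqrt\Delta$. This function is close to $f$, and its tail is small enough at degree $\wt O(\sqrt\Delta/\eps)$. It is also still monotone, which truncating $f$ would not guarantee.

\item \textsl{Bounding the depth.} The OSSS inequality shows that $g$ has an influential variable as long as $f$ is far from constant. This gives $D=\poly(\Delta/\eps)$ and Theorem~\ref{thm:main}. For Theorem~\ref{thm:small} we take $g=f$ and $t=O(\log(s/\eps))$. Since $D$ is the base of the running time, it must now be polylogarithmic in $1/\eps$. We get this by showing that total influence decays geometrically, even with approximate estimates.
\end{enumerate}

\section{Discussion and future work}

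We do not obtain a $\poly(n,s,1/\eps)$-time algorithm. The factor $\log\log(s/\eps)$ in Theorem~\ref{thm:small} comes from listing all sets of $O(\log(s/\eps))$ variables on a branch of polylogarithmic length. Removing it is the main question left open.

A second question is whether Theorem~\ref{thm:cert} holds with $C(f)$ in place of the depth. Our proof needs $f$ to have low degree, and the degree of a monotone function can be as large as $C(f)^2$.

Finally, Claim~\ref{claim:cdnf} gives an almost polynomial bound for monotone DNFs whose CNFs have quasipolynomial size, while~\cite{FG26} gives a superpolynomial lower bound when the CNF size is unrestricted. It would be interesting to know how the true complexity depends on the two sizes.

\section{Preliminaries}

Logarithms are in base two, boldface denotes random variables, and inputs are uniform unless stated otherwise. By ``w.h.p.''\ we mean with probability at least $1-(n+1)^{-2}$. Decision trees never read a variable twice on a path.

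\paragraph{Fourier analysis.}
See~\cite{OD14} for background. Let $\chi_A(x)=\prod_{i\in A}(2x_i-1)$ and $\wh u(A)=\E[u(\bx)\chi_A(\bx)]$. We write $\wh u(i)$ for $\wh u(\{i\})$ and $\|\wh u\|_1$ for $\sum_A|\wh u(A)|$. The parts of $u$ of degree at most $t$ and above $t$ are $u^{\le t}$ and $u^{>t}$. If a restriction $\pi$ fixes the variables in $L$, then the restricted function $u_\pi$ satisfies
\begin{equation}\label{eq:restrict}
\wh{u_\pi}(B)=\sum_{A\subseteq L}\wh u(A\cup B)\,\chi_A(\pi)\qquad\text{for all }B\subseteq[n]\setminus L .
\end{equation}
For $\rho\in[0,1]$, let $\Noise_\rho u(x)=\E[u(\by)]$, where each $\by_i$ independently equals $x_i$ with probability $\rho$ and is a fresh random bit otherwise. This operator multiplies $\wh u(A)$ by $\rho^{|A|}$. It is an average of monotone substitutions, so it preserves monotonicity.

\paragraph{Influence.}
If $u$ is monotone and real-valued, then
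\[ \wh u(i)=\tfrac12\E[u_{x_i=1}-u_{x_i=0}]\ge0. \]
We call this the \emph{influence} of $i$, and we let $I(u)=\sum_i\wh u(i)$. For Boolean $u$, these are half the usual quantities.

The following four statements are known. We prove them in Appendix~\ref{app} in the form we need.

\begin{fact}[Trees and their spectra]\label{fact:tree}
If a tree $T$ of size $S$ computes $f:\zo^n\to\zo$, then $\Delta(T)\le\log S$, $\|\wh f\|_1\le S$, and $\|f^{>t}\|_2^2\le S2^{-t}$ for every integer $t\ge0$. If $T$ has depth $d$, then $f$ has degree at most $d$ and its coefficients are integer multiples of $2^{-d}$.
\end{fact}

\begin{lemma}[Two-function OSSS inequality~\cite{OSSS05}]\label{lem:osss}
If a tree $T$ computes $f:\zo^n\to[0,1]$ and $g:\zo^n\to\mathbb R$ is monotone, then $\Cov[f,g]\le\Delta(T)\cdot\max_i\wh g(i)$.
\end{lemma}

\begin{lemma}[\cite{OS07}]\label{lem:os}
If a tree $T$ computes $f:\zo^n\to[0,1]$, then $\sum_i\wh f(i)\le\frac12\sqrt{\Delta(T)}$.
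\end{lemma}

\begin{lemma}[Total influence and variance]\label{lem:inf}
Let $f:\zo^n\to[0,1]$ be monotone.
\begin{enumerate}
\item[(a)] $\Var[f]\le I(f)/2$, and $\|f-\Noise_{1-\lambda}f\|_2^2\le\lambda I(f)/2$ for all $\lambda\in[0,1]$.
\item[(b)] (Cf.~\cite{BLT20}.) If $f$ is Boolean and has a tree of size $S$, then $I(f)\le 2m\Var[f]+Sm2^{-m}$ for every integer $m\ge1$.
\end{enumerate}
\end{lemma}

\section{First component: Following a branch that no example reaches}\label{sec:alg}

In this section $f:\zo^n\to[0,1]$ is any monotone function. The algorithm has four parameters: a correlation $\rho\in(0,1]$, a degree $t\ge1$, a depth $D\ge1$, and an accuracy $\theta>0$. We write $g=\Noise_\rho f$.

The learner draws
\[ N=\big\lceil 2\theta^{-2}\ln\big(2(n+1)^{t+2}\big)\big\rceil \]
examples and stores them. Let $\wt f(A)$ be the average of $f(x)\chi_A(x)$ over the sample. Define a polynomial $p$ by
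\[
\wh p(A)=\begin{cases}\rho^{|A|}\wt f(A)&\text{if $|A|\le t$ and $|\wt f(A)|\ge2\theta$,}\\ 0&\text{otherwise.}\end{cases}
\]
We never write $p$ down. Its coefficients are computed from the sample when they are needed. The hypothesis is Algorithm~\ref{alg}.

\begin{algorithm}
\begin{algorithmic}[1]
\Require The stored sample and an input $x^\star$.
\State $L\gets\varnothing$
\While{$|L|<\min\{D,n\}$}
\State For each $i\notin L$, compute $e_i=\sum_{A\subseteq L,\ |A|<t}\wh p(A\cup\{i\})\,\chi_A(x^\star)$
\State Add to $L$ the index $i$ with the largest $e_i$, breaking ties by the smallest index
\EndWhile
\State $q(x^\star)\gets\sum_{A\subseteq L,\ |A|\le t}\wh p(A)\,\chi_A(x^\star)$
\State \Return $h(x^\star)=1$ if $q(x^\star)\ge1/2$, and $h(x^\star)=0$ otherwise
\end{algorithmic}
\caption{Evaluating the hypothesis}\label{alg}
\end{algorithm}

The set $L$ has at most $(D+1)^t$ subsets of size at most $t$, and each coefficient takes $O(Nt)$ operations to compute. The running time is therefore
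\begin{equation}\label{eq:time}
\wt O(n)\cdot\poly\big((D+1)^t,\ 1/\theta\big).
\end{equation}

\subsection{Accuracy of the estimates}

Call the sample \emph{good} if $|\wt f(A)-\wh f(A)|\le\theta$ for all $|A|\le t$. By Hoeffding's inequality and a union bound over at most $(n+1)^t$ sets, the sample is good w.h.p. From now on we fix a good sample.

Algorithm~\ref{alg} is then a deterministic decision tree in $x^\star$, because each choice depends only on the bits already read. Let $\bpi_j$ be the restriction it reaches after $j$ steps on a uniformly random input. By~\eqref{eq:restrict}, at a restriction $\pi$ the algorithm computes $e_i=\wh{p_\pi}(i)$, and at the end it computes $q=\wh{p_\pi}(\varnothing)$. Define
\[ \err(\pi)=\max_{|B|\le1}\big|\wh{p_\pi}(B)-\wh{g_\pi}(B)\big|, \]
where $B$ ranges over sets of variables left free by $\pi$.

\begin{lemma}[Extrapolation]\label{lem:extrap}
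For every $j\le\min\{D,n\}$,
\[
\E\big[\err(\bpi_j)^2\big]^{1/2}\ \le\ \|g^{>t}\|_2+\min\Big\{3\theta(D+1)^t,\ \big(3\theta\|\wh f\|_1\big)^{1/2}\Big\}.
\]
\end{lemma}

\begin{proof}
The restrictions reached after $j$ steps partition the cube. So for any fixed function $u$, Parseval's identity on each part gives
\begin{equation}\label{eq:bessel}
\E\Big[\max_{|B|\le1}\wh{u_{\bpi_j}}(B)^2\Big]\le\E\big[\|u_{\bpi_j}\|_2^2\big]=\|u\|_2^2 .
\end{equation}
Write $p-g=v-g^{>t}$, where $v=p-g^{\le t}$. Applying~\eqref{eq:bessel} to $g^{>t}$ accounts for the first term of the bound.

We claim that
\[ |\wh v(A)|\le\min\{3\theta,|\wh f(A)|\}\qquad\text{for all }|A|\le t. \]
If $|\wt f(A)|<2\theta$, then $|\wh v(A)|\le|\wh f(A)|\le3\theta$. Otherwise $|\wh v(A)|\le\theta\le|\wh f(A)|$.

The claim bounds the contribution of $v$ in two ways. By~\eqref{eq:restrict}, $|\wh{v_\pi}(B)|\le3\theta(D+1)^t$ whenever $\pi$ fixes at most $D$ variables. Alternatively, $\|v\|_2^2\le3\theta\|\wh f\|_1$, and we can apply~\eqref{eq:bessel} to $v$. The triangle inequality in $L^2$ finishes the proof.
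\end{proof}

\subsection{Progress along the branch}

Let $\eta$ be any upper bound on the right side of Lemma~\ref{lem:extrap}, and let $\sigma=\|f-g\|_2^2$. We track three quantities:
\[
V_j=\E\big[\Var[f_{\bpi_j}]\big],\qquad
I_j=\E\big[I(g_{\bpi_j})\big],\qquad
\gamma_j=\E\Big[\max_{i\text{ free}}\wh{g_{\bpi_j}}(i)\Big].
\]
By the law of total variance, $V_j$ is nonincreasing. We write $V$ for its final value, at $j=\min\{D,n\}$. If $n\le D$, then $V=0$.

\begin{lemma}[One step]\label{lem:step}
For every $j<\min\{D,n\}$, we have $0\le I_{j+1}\le I_j-\gamma_j+2\eta$.
\end{lemma}

\begin{proof}
Every restriction of $g$ is monotone, so $I_{j+1}\ge0$. Suppose that the algorithm picks $i^\star$ at $\pi$. For each other free variable $i$, the coefficient $\wh{g_\pi}(i)$ is the average of the corresponding coefficients at the two children of $\pi$. Hence the average total influence at the children is $I(g_\pi)-\wh{g_\pi}(i^\star)$. Since $i^\star$ maximizes $\wh{p_\pi}(i)$,
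\[ \wh{g_\pi}(i^\star)\ge\max_i\wh{g_\pi}(i)-2\err(\pi). \]
Now take expectations and use $\E[\err(\bpi_j)]\le\eta$.
\end{proof}

\begin{lemma}[Error of the hypothesis]\label{lem:final}
We have $\|f-q\|_2^2\le3(V+\sigma+\eta^2)$. If $f$ is Boolean, then $\Pr[h(\bx)\ne f(\bx)]\le12(V+\sigma+\eta^2)$.
\end{lemma}

\begin{proof}
Let $\pi$ be the final restriction on input $x$. Then
\[
f(x)-q(x)=\big(f(x)-\E[f_\pi]\big)+\E[(f-g)_\pi]+\big(\wh{g_\pi}(\varnothing)-\wh{p_\pi}(\varnothing)\big).
\]
The three terms have mean squares at most $V$, $\sigma$ and $\eta^2$. For Boolean $f$, a wrong prediction implies $|f(x)-q(x)|\ge1/2$.
\end{proof}

\section{Completing the proofs of Theorems~\ref{thm:main} and~\ref{thm:small}}

In this section $f$ is Boolean and $\kappa=\eps/60$.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

Let $T$ compute $f$, with $\Delta(T)\le\Delta$. Set
\[
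\lambda=\frac1{\lceil\sqrt\Delta/\kappa\rceil},\qquad \rho=1-\lambda,\qquad \eta=\frac{\kappa^2}{4\Delta},
\]
\[
D=\Big\lceil\frac{\Delta^{3/2}}{\kappa^2}\Big\rceil,\qquad
t=\Big\lceil\frac{\ln(2/\eta)}{\lambda}\Big\rceil,\qquad
\theta=\frac{\eta}{6(D+1)^t}.
\]

\paragraph{Correctness.}
We have $\|g^{>t}\|_2\le\rho^t\le\eta/2$, so $\eta$ does bound the right side of Lemma~\ref{lem:extrap}. Lemmas~\ref{lem:os} and~\ref{lem:inf}(a) give
\[ I_0=\rho I(f)\le\sqrt\Delta/2\qquad\text{and}\qquad\sigma\le\lambda\sqrt\Delta/4\le\kappa/4 . \]

We show that $V\le3\kappa$, and for this we may assume $n>D$. For a restriction $\pi$, let $\Delta_\pi$ be the expected depth of the tree for $f_\pi$ obtained by pruning $T$. It is at most the conditional expectation, given $\pi$, of the number of variables $T$ reads. Hence $\E[\Delta_{\bpi_j}]\le\Delta$.

Put $K=\Delta/\kappa$. When $\Delta_\pi\le K$, we bound $\Cov[f_\pi,g_\pi]$ by Lemma~\ref{lem:osss}. Otherwise we bound it by $1/4$, which is valid because both functions take values in $[0,1]$. By Markov's inequality, the second case has probability at most $\kappa$. Thus
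\[ \E\big[\Cov[f_{\bpi_j},g_{\bpi_j}]\big]\le K\gamma_j+\kappa/4 . \]
Next,
\[ \Var[f_\pi]\le\Var[f_\pi]+\Var[g_\pi]=\Var[(f-g)_\pi]+2\Cov[f_\pi,g_\pi]. \]
Taking expectations, we get for every $j<D$ that
\begin{equation}\label{eq:Vj}
V\le V_j\le\sigma+2K\gamma_j+\kappa/2 .
\end{equation}
Summing Lemma~\ref{lem:step} over $j<D$ shows that the average of the $\gamma_j$ is at most $I_0/D+2\eta$. Averaging~\eqref{eq:Vj} therefore gives
\[
V\le\sigma+\frac{2KI_0}{D}+4K\eta+\frac\kappa2\le\frac\kappa4+\kappa+\kappa+\frac\kappa2\le3\kappa .
\]
So $V+\sigma+\eta^2\le4\kappa$, and by Lemma~\ref{lem:final} the error is at most $48\kappa\le\eps$.

\paragraph{Running time.}
We have $D=\poly(\Delta/\eps)$ and $t=O(\sqrt\Delta\log(\Delta/\eps)/\eps)$. Both $(D+1)^t$ and $1/\theta$ are at most $\exp(O(\sqrt\Delta\log^2(\Delta/\eps)/\eps))$, so the bound follows from~\eqref{eq:time}. \qed

\subsection{Proof of Theorem~\ref{thm:small}}

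We prove a more general statement, in which the size of the tree enters the running time only through its logarithm.

\begin{lemma}\label{lem:general}
Let $f:\zo^n\to\zo$ be monotone with a tree of size $S$. Put
\[ m=\lceil2\log(S/\kappa)\rceil\qquad\text{and}\qquad\eta=\frac{\kappa}{4m^2}, \]
and suppose that $\|f^{>t}\|_2\le\eta/2$ for an integer $t\ge1$. Given $S$ and $t$, we can w.h.p.\ learn $f$ to error $\eps$ in time $\wt O(n)\cdot m^{O(t)}\poly(1/\eps)$, using at most $\poly(S/\eps)\cdot t\log n$ examples.
\end{lemma}

\begin{proof}
Take $\rho=1$, so that $g=f$ and $\sigma=0$. Let
\[ D=2m^3\qquad\text{and}\qquad\theta=\max\Big\{\frac{\eta}{6(D+1)^t},\ \frac{\eta^2}{12S}\Big\}. \]
Since $\|\wh f\|_1\le S$, the minimum in Lemma~\ref{lem:extrap} is at most $\eta/2$. So $\eta$ bounds the right side of that lemma. The time bound follows from~\eqref{eq:time}, and the sample bound follows from $\theta\ge\eta^2/(12S)$.

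We show that $V\le3\kappa/2$, again assuming $n>D$. Since $m\ge4$, we have $m\le2^{m/2}$, and so $Sm2^{-m}\le\kappa$. Every restriction of $f$ has a tree of size at most $S$, whose expected depth is at most $\log S\le m$. Lemmas~\ref{lem:osss} and~\ref{lem:inf}(b) therefore give
\[ V_j\le m\gamma_j\qquad\text{and}\qquad I_j\le2mV_j+\kappa . \]
Hence $\gamma_j\ge(I_j-\kappa)/(2m^2)$. Substituting this and $2\eta=\kappa/(2m^2)$ into Lemma~\ref{lem:step} yields
\[ I_{j+1}-2\kappa\le\Big(1-\frac1{2m^2}\Big)(I_j-2\kappa). \]
By Lemma~\ref{lem:os}, $I_0\le m$. It follows that $I_D\le2\kappa+me^{-m}\le3\kappa$, and Lemma~\ref{lem:inf}(a) gives $V\le3\kappa/2$. By Lemma~\ref{lem:final}, the error is at most $12(3\kappa/2+\eta^2)\le\eps$.
\end{proof}

For Theorem~\ref{thm:small}, take $S=s$ and $t=\lceil\log(4s/\eta^2)\rceil$. Fact~\ref{fact:tree} gives $\|f^{>t}\|_2\le\eta/2$. Both $m$ and $t$ are $O(\log(s/\eps))$, so $m^{O(t)}=(s/\eps)^{O(\log\log(s/\eps))}$. \qed

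\section{Lower bound: Proof of Claim~\ref{claim:lb}}

We use random monotone DNFs in the manner of Talagrand~\cite{Tal96}.

\begin{lemma}\label{lem:terms}
There is a constant $c>0$ such that the following holds for all large $d$ and all integers $w$ with $\sqrt d\le w\le d/100$. There is a list of monotone terms on $d$ variables, each of width $w$, such that at least a $c\sqrt d/w$ fraction of the inputs satisfy exactly one term.
\end{lemma}

\begin{proof}
An input of Hamming weight $k$ satisfies a uniformly random term of width $w$ with probability $a_k=\binom kw/\binom dw$. Let $k_0=\lceil d/2\rceil$, and draw $M=\lfloor1/a_{k_0}\rfloor$ terms independently. Note that $a_{k_0}\le0.6^w$.

For $k\ge k_0$ we have $1\le a_{k+1}/a_k=1+w/(k+1-w)\le1+3w/d$. So for $k_0\le k\le k_0+d/(3w)$, we have $1/2\le Ma_k\le e$ and $a_k\le1/2$. An input of such a weight satisfies exactly one term with probability $Ma_k(1-a_k)^{M-1}=\Omega(1)$.

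There are at least $d/(3w)$ such weights. All lie within $\sqrt d$ of $d/2$, so each has probability $\Omega(1/\sqrt d)$. Some outcome of the draw does at least as well as the expectation.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:lb}]
Let $\eps_0=c/10$ and $w=\lfloor\min\{c\sqrt d/(5\eps),\,d/100\}\rfloor$, which is at least $\sqrt d$. Take the $M$ terms of Lemma~\ref{lem:terms}. For $b\in\zo^M$, define $f_b(x)$ to be $0$ if $x$ satisfies no term, $b_j$ if it satisfies only the $j$th term, and $1$ if it satisfies two or more. Every $f_b$ is monotone.

Choose $b$ uniformly at random. Each example or query reveals at most one bit $b_j$, and that bit affects at most a $2^{-w}$ fraction of the inputs. Suppose that the learner sees at most $c\sqrt d\,2^w/(2w)$ labels. Then the unrevealed bits determine $f_b$ on a set of measure at least $c\sqrt d/(2w)$.

Given the learner's view, these bits are uniform, and complementing them all complements $f_b$ on that set. So with probability at least $1/2$, the hypothesis has error at least $c\sqrt d/(4w)>\eps$. A successful learner must therefore see $2^{\Omega(w)}$ labels.
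\end{proof}

\section{Algorithms for other settings}\label{sec:other}

\subsection{Certifying a monotone function from random examples}

We follow the plan of~\cite{BKLT22}: find an arbitrary certificate, use it repeatedly to certify $x^\star$, and trim the result as in Angluin's algorithm~\cite{Ang88}. Extrapolation takes the place of queries.

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
Draw the sample of Section~\ref{sec:alg} with $t=d$ and $\theta=2^{-d}/3$, and suppose that it is good. By Fact~\ref{fact:tree}, rounding $\wt f(A)$ to the nearest multiple of $2^{-d}$ recovers $\wh f(A)$ for all $|A|\le d$, and all other coefficients vanish. By~\eqref{eq:restrict}, for \emph{any} restriction $\pi$ of $O(d^3)$ variables, we can compute the mean and all the influences of $f_\pi$ exactly in time $\wt O(n)\cdot d^{O(d)}$. In particular, we can test whether $f_\pi$ is constant. The following steps make $O(d^3)$ such computations.

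\smallskip\noindent\emph{An arbitrary certificate.}
Let $f'$ be a nonconstant restriction of $f$, with mean $\mu$. It has a tree of depth at most $d$, so its odds $\mu/(1-\mu)$ lie in $[2^{-d},2^d]$. By Lemma~\ref{lem:osss}, its most influential variable $i$ has $\wh{f'}(i)\ge\mu(1-\mu)/d$. Setting $x_i=1$ raises the mean by $\wh{f'}(i)$. Unless the function becomes the constant $1$, this multiplies the odds by at least
\[ \frac{1+(1-\mu)/d}{1-\mu/d}\ge1+\frac1d . \]
Repeating this step, we find a set $A$ of at most $2d^2+1$ variables such that setting all of them to $1$ makes $f'$ the constant $1$.

\smallskip\noindent\emph{A certificate for $x^\star$.}
Start with $f'=f$. While $f'$ is nonconstant, find such a set $A$ and fix its variables as in $x^\star$. Every certificate for a $0$-input of $f'$ intersects $A$, since otherwise some input would be certified both ways. So each round lowers by at least one the largest certificate size that a $0$-input needs. This size starts at no more than $d$, and it is positive while $f'$ is nonconstant. After at most $d$ rounds, we have fixed a set $L$ of $O(d^3)$ variables and $f'$ is a constant $b$. Necessarily $b=f(x^\star)$.

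\smallskip\noindent\emph{Trimming.}
By monotonicity, $R=\{i\in L:x^\star_i=b\}$ is also a certificate. Go through its elements once, deleting each one whose removal leaves a certificate. The resulting set $R$ is minimal. Let $z$ equal $b$ on $R$ and $1-b$ elsewhere. By minimality and monotonicity, flipping any coordinate of $z$ in $R$ changes $f$. So every certificate for $z$ contains $R$, and $|R|\le C(f)$.
\end{proof}

\subsection{Functions with small certificates or small normal forms}

We combine Lemma~\ref{lem:general} with three known facts.

\begin{fact}[See~\cite{BdW02}]\label{fact:dc}
Every Boolean function $f$ has a decision tree of depth at most $C(f)^2$.
\end{fact}

\begin{fact}[\cite{Man95}; see~\cite{OD14}]\label{fact:man}
Let $0<\delta\le1/2$. A DNF $f$ of width $k$ has $\|f^{>t}\|_2^2\le\delta$ for some $t=O(k\log(1/\delta))$. For a DNF with $s$ terms, one can take $t=O(\log(s/\delta)\log(1/\delta))$.
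\end{fact}

\begin{fact}[\cite{EH89}; see~\cite{JRSW99}]\label{fact:eh}
A function of $r\ge2$ variables that has a DNF and a CNF with $M$ terms and clauses in total has a decision tree of size $2^{O(\log^2M\log r)}$.
\end{fact}

\begin{claim}\label{claim:k}
Monotone functions with $C(f)\le k$ are learnable to error $\eps$ from uniformly random examples in time $\wt O(n)\cdot\exp(O(k\log^2(k/\eps)))$.
\end{claim}

\begin{proof}
By Fact~\ref{fact:dc}, we may take $S=2^{k^2}$ in Lemma~\ref{lem:general}. Then $\log m$ and $\log(1/\eta)$ are both $O(\log(k/\eps))$. The certificates of the $1$-inputs form a DNF of width $k$, so Fact~\ref{fact:man} allows $t=O(k\log(k/\eps))$.
\end{proof}

\begin{claim}\label{claim:cdnf}
Fix $c\ge1$, and let $s\ge4$ and $\eps\ge(\log s)^{-c}$. Monotone functions that have a DNF with $s$ terms and a CNF with $s'\le2^{(\log s)^c}$ clauses are learnable to error $\eps$ from uniformly random examples in time $\wt O(n)\cdot s^{O_c((\log\log s)^2)}$.
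\end{claim}

\begin{proof}
We may take both formulas to be monotone. If $f$ changes value when $x_i$ is flipped at some input, then some term and some clause have exactly the variable $x_i$ in common. So $f$ depends on at most $ss'$ variables. By Fact~\ref{fact:eh}, we may take $\log S=O((\log s)^{3c})$ in Lemma~\ref{lem:general}. Then $m$ and $1/\eta$ are polylogarithmic in $s$, and Fact~\ref{fact:man} allows $t=O_c(\log s\log\log s)$.
\end{proof}

\subsection{Monotone forests}

Theorem~\ref{thm:main} extends to averages of any number of trees. Only the average has to be monotone.

\begin{claim}
Let $f:\zo^n\to[0,1]$ be monotone. Suppose that $f=\E[\boldsymbol T]$ for a random decision tree $\boldsymbol T$ with leaves in $[0,1]$ and $\E[\Delta(\boldsymbol T)]\le\Delta$. From uniformly random examples, and within the time bound of Theorem~\ref{thm:main}, we can w.h.p.\ learn a function $q$ with $\|f-q\|_2^2\le\eps$.
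\end{claim}

\begin{proof}
Section~\ref{sec:alg} applies to $[0,1]$-valued functions. The argument of Section~\ref{sec:proofmain} uses the tree only through Lemmas~\ref{lem:osss} and~\ref{lem:os}. Their left sides are linear in $f$, so we may average them over $\boldsymbol T$. For Lemma~\ref{lem:os} we also use Jensen's inequality, and $\Delta_\pi$ becomes the average expected depth of the pruned trees. Lemma~\ref{lem:final} then gives $\|f-q\|_2^2\le12\kappa\le\eps$.
\end{proof}

\appendix
\section{Decision trees and influence}\label{app}

\begin{proof}[Proof of Fact~\ref{fact:tree}]
A leaf of depth $k$ is reached with probability $2^{-k}$. So $\Delta(T)$ is the entropy of the leaf that is reached, which is at most $\log S$.

The indicator of a leaf of depth $k$ has degree $k$, and it has $2^k$ nonzero coefficients, each equal to $\pm2^{-k}$. Summing over the $1$-leaves gives the bound on $\|\wh f\|_1$ and both statements about depth $d$.

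Deleting the indicators of leaves deeper than $t$ leaves a polynomial of degree at most $t$ whose squared distance from $f$ is at most $S2^{-t}$. This bounds $\|f^{>t}\|_2^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:osss}]
Let $\bx$ and $\by$ be independent and uniform, and suppose that $T$ reads the variables $i_1,\dots,i_r$ on $\bx$. For $0\le j\le r$, let $\bu^j$ agree with $\bx$ on $i_{j+1},\dots,i_r$ and with $\by$ elsewhere. Then $\bu^r=\by$. Also, $\bu^0$ is uniform and $f(\bu^0)=f(\bx)$. Therefore
\[
\Cov[f,g]=\E\big[f(\bx)\big(g(\bu^0)-g(\bu^r)\big)\big]\le\E\Big[\sum_{j=1}^{r}\big|g(\bu^{j-1})-g(\bu^j)\big|\Big].
\]
Condition on $\bx$ reaching a given internal node of depth $j-1$, which reads $x_i$. The string $\bu^{j-1}$ uses none of the bits conditioned on, and it does not use $\by_i$. It is uniform, and $\bu^j$ is obtained from it by replacing coordinate $i$ with the independent bit $\by_i$. As $g$ is monotone, the $j$th term has conditional expectation $\wh g(i)$. The probabilities of reaching the internal nodes sum to $\Delta(T)$.
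\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:os}]
Let $Z(x)$ be the sum of $2x_i-1$ over the variables that $T$ reads on $x$. Given the leaf, $f$ is fixed and the unread bits are unbiased. Hence
\[ \sum_i\wh f(i)=\E\big[(f(\bx)-\tfrac12)Z(\bx)\big]. \]
Now $Z(\bx)$ is a simple random walk run for a bounded stopping time with mean $\Delta(T)$, so $\E[Z(\bx)^2]=\Delta(T)$. The claim follows by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inf}]
(a) The function $\partial_if=\frac12(f_{x_i=1}-f_{x_i=0})$ takes values in $[0,\frac12]$ and has mean $\wh f(i)$. So
\[ \sum_A|A|\wh f(A)^2=\sum_i\|\partial_if\|_2^2\le I(f)/2 . \]
This sum is at least $\Var[f]$. The second bound follows because $(1-(1-\lambda)^{|A|})^2\le\lambda|A|$.

(b) Let $b$ be the less likely value of $f$, so that $\Pr[f(\bx)=b]\le2\Var[f]$. Let $\mathrm{sens}(x)$ be the number of coordinates whose flip changes $f(x)$. Each edge of the cube on which $f$ changes has exactly one endpoint with value $b$. Hence
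\[ I(f)=\E\big[\mathrm{sens}(\bx)\cdot\mathbf 1[f(\bx)=b]\big]. \]
The sensitivity of $x$ is at most the depth of its leaf. Leaves of depth at most $m$ therefore contribute at most $2m\Var[f]$ in total. Each leaf of depth $k>m$ contributes at most $k2^{-k}\le m2^{-m}$.
\end{proof}

\end{document}
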